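# The Tate conjecture for Siegel modular threefolds and elliptic modular surfaces over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tate conjecture, in all codimensions, for Siegel modular threefolds of every level over every finite field of characteristic prime to the level. We deduce that, for every $N\ge3$ and all primes $p$ outside an explicit set of density zero, the elliptic modular surface $E(N)$ satisfies the Tate conjecture over $\overline{\mathbb F}_p$. We also compute its Mordell–Weil rank, which can be arbitrarily large. The main tool is a Lefschetz theorem: a smooth projective threefold over $\overline{\mathbb F}_p$ satisfies the Tate conjecture if the components of one ample divisor do, however singular that divisor is.

## 1. Introduction

Let $\mathbb F=\overline{\mathbb F}_p$, let $\ell\ne p$ be a prime, and let $Z$ be a smooth projective variety over $\mathbb F$. Choose a model of $Z$ over a finite field. Let
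$$T^i(Z)\subset H^{2i}(Z,\mathbb Q_\ell(i))$$
be the largest Frobenius-stable subspace on which all eigenvalues are roots of unity. We say that $Z$ *satisfies the Tate conjecture* if $T^i(Z)$ is spanned by algebraic classes for all $i$ and $\ell$.

This is the strong form of the conjecture. It implies that homological and numerical equivalence agree on $Z$. For every model over a finite field, it also implies that Galois-invariant classes are algebraic and that the poles of the zeta function have the predicted orders.

For $N\geq3$, let $E(N)\to X(N)$ be the universal generalized elliptic curve with level $N$ structure over $\mathbb Z[1/N,\zeta_N]$ [DR]. In characteristic zero its Mordell–Weil group is finite [Sh1]. In characteristic $p$ the Tate conjecture often predicts sections of infinite order. These cannot lift to characteristic zero, and the problem is to show that they exist.

### Previous results

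Shioda settled the K3 case $N=4$ [Sh1, Sh2]. The rank over $\mathbb F$ is $0$ for $p\equiv1$ and $2$ for $p\equiv3 \pmod 4$. For general $N$, Lodh [Lo] proved the conjecture over the prime field $\mathbb F_p$ for $p\equiv1\pmod N$ outside a set of density zero. He also treated the case of a formal Brauer group of finite height. In the first of these results the Mordell–Weil group is finite, so no new divisors occur.

The Tate conjecture for divisors is known for abelian varieties and products of curves [Ta1], for K3 surfaces, and for further families with $h^{2,0}=1$ (see [HYZ, GY]). A recent preprint [OA] treats abelian varieties over finite fields in all codimensions. These results do not cover $E(N)$, whose geometric genus grows like $N^3$. For Siegel modular threefolds, Weissauer [We] proved the Tate conjecture for divisors over number fields.

### New results

Let $\mathcal F_N$ be the set of newforms $f$ of weight $3$ whose level $N_f$ divides $N^2$ and whose character $\varepsilon_f$ has conductor dividing $N$. Since $\Gamma(N)$ is conjugate to $\Gamma_0(N^2)\cap\Gamma_1(N)$, the space $S_3(\Gamma(N))$ has the basis
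$$f(d\tau/N),\qquad f\in\mathcal F_N,\quad d\mid N^2/N_f. \tag{1}$$
For an imaginary quadratic field $K$, let $s_K(N)$ be the number of these basis elements for which $f$ has complex multiplication (CM) by $K$. Put
$$r(N,p)=2\sum_{K:\ p\text{ inert in }K}s_K(N).$$
Let $\Sigma_N$ be the set of primes $p\nmid N$ such that $a_p(f)/p$ is an algebraic integer for some $f\in\mathcal F_N$ without CM.

**Theorem A.** *Let $N\ge3$ and $p\nmid N$.*

1. *All Tate classes in the CM part of $H^2(E(N)_{\mathbb F},\mathbb Q_\ell(1))$ are algebraic. The universal elliptic curve over $\mathbb F(X(N))$ has Mordell–Weil rank at least $r(N,p)$.*
2. *If $p\notin\Sigma_N$, then $E(N)_{\mathbb F}$ satisfies the Tate conjecture and the rank equals $r(N,p)$. For every finite field $\mathbb F_q\ni\zeta_N$ of characteristic $p$, the universal elliptic curve over $\mathbb F_q(X(N))$ has finite Tate–Shafarevich group and satisfies the full Birch–Swinnerton-Dyer conjecture.*
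3. *The set $\Sigma_N$ has density zero.*

For example, let $N>3$ be a prime with $N\equiv3\pmod4$, and let $p$ be a quadratic non-residue modulo $N$. Then
$$r(N,p)=(N+1)\,h(-N),$$
where $h(-N)$ is the class number of $\mathbb Q(\sqrt{-N})$.

For $p\in\Sigma_N$, we do not prove that the Tate classes coming from non-CM forms are algebraic. The next theorem has no exceptional primes.

**Theorem B.** *Let $M\ge3$ and $p\nmid M$. The Igusa compactification over $\mathbb F$ of the moduli space of principally polarized abelian surfaces with level $M$ structure satisfies the Tate conjecture.*

Both theorems rest on the following general result.

**Theorem C.** *Let $Y$ be a smooth projective threefold over $\mathbb F$ and $D$ an effective ample divisor on $Y$. Suppose that a desingularization of each irreducible component of $D$ satisfies the Tate conjecture. Then $Y$ satisfies the Tate conjecture.*

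### Method

De Jong and Morrow reduced the Tate conjecture for divisors to the case of surfaces [Mo, Theorem 4.3]. Morrow shows that a $\mathbb Q$-line bundle on a smooth ample divisor extends if its crystalline class does [Mo, Corollary 1.5]. From this work we take the idea of using a $p$-adic class to deform line bundles.

Our divisor is reducible and singular. Moreover, a Tate class restricts only to a $\mathbb Q_p$-combination of line bundles, and the local deformation theorem is false with such coefficients [LP]. We use Minkowski's theorem to replace this combination by an actual line bundle that is small compared with the order to which it deforms. An auxiliary-function argument then shows that such a line bundle is close to one on $Y$.

For Theorem B we construct an ample divisor whose components are dominated by products of modular curves. Ample divisors supported on special loci were used in a different way by Maulik [Ma] for K3 surfaces.

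For Theorem A we use the fact that elliptic modular surfaces lie in the boundary of Siegel threefolds. CM forms of weight $3$ extend to holomorphic $2$-forms on the threefold. These $2$-forms are known (see [We], and [OY] for an example); we give the construction in order to control the level.

## 2. Preliminaries over a finite field

Let $k\subset\mathbb F$ be a finite field and $Z$ a projective $k$-scheme. The group $\operatorname{Pic}_{Z/k}(k)$ and its subgroup $\operatorname{Pic}(Z)$ are finitely generated, and their numerically trivial elements are torsion. This holds because $\operatorname{Pic}^\tau_{Z/k}$ is of finite type and the Néron–Severi group is finitely generated [SGA6, XIII].

Write
$$\operatorname{Br}(Z)=H^2_{\text{ét}}(Z,\mathbb G_m),\qquad \mathsf H(Z)=\varprojlim_n H^2_{\mathrm{fppf}}(Z,\mu_{p^n}),\qquad T_p=\operatorname{Hom}(\mathbb Q_p/\mathbb Z_p,-).$$
The Kummer sequence gives a functorial exact sequence
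$$0\to\operatorname{Pic}(Z)\otimes\mathbb Z_p\to\mathsf H(Z)\to T_p\operatorname{Br}(Z)\to0. \tag{2}$$

We use the following standard facts for smooth projective $Z$.

* **(T1)** There is a functorial isomorphism $\mathsf H(Z)_{\mathbb Q}\cong H^2_{\rm cris}(Z/W(k))_{\mathbb Q}^{\varphi=p}$, compatible with Chern classes [Il, II.5; Mi2].
* **(T2)** For any $\ell\ne p$, the map $\operatorname{Pic}(Z)\otimes\mathbb Q_\ell\to H^2(Z_{\mathbb F},\mathbb Q_\ell(1))^{\operatorname{Gal}(\mathbb F/k)}$ is surjective if and only if $\operatorname{Pic}(Z)\otimes\mathbb Q_p\to\mathsf H(Z)_{\mathbb Q}$ is. By (2), this means $T_p\operatorname{Br}(Z)=0$. In that case the eigenvalue $1$ of Frobenius is semisimple [Ta2, §2; Mo, §4].
* **(T3)** A surface over $\mathbb F$ that is rationally dominated by a product of two curves satisfies the Tate conjecture [Ta1; Ta2, §5].

**Lemma 2.1.** *Let $Z$ be a projective $k$-scheme of pure dimension $2$. Let $\widetilde Z$ be the disjoint union of desingularizations of its reduced irreducible components. Then $T_p\operatorname{Br}(Z)\to T_p\operatorname{Br}(\widetilde Z)$ is injective.*

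*Proof.* The functor $T_p$ is left exact. It vanishes on finitely generated groups and on groups of finite exponent. We factor $\widetilde Z\to Z$ into three steps.

*(a) Reduction.* If $Z_0\subset Z$ is defined by a square-zero ideal $I$, the kernel of $\operatorname{Br}(Z)\to\operatorname{Br}(Z_0)$ is a quotient of $H^2(Z,I)$, so it is killed by $p$. We may therefore assume that $Z$ is reduced.

*(b) Normalization.* Let $Z'\to Z$ be the normalization, and let $C\subset Z$ and $C'\subset Z'$ be the conductor subschemes. Omitting finite direct images, we have an exact sequence of étale sheaves
$$1\to\mathbb G_{m,Z}\to\mathbb G_{m,Z'}\times\mathbb G_{m,C}\to\mathbb G_{m,C'}\to1.$$
The kernel of $\operatorname{Br}(Z)\to\operatorname{Br}(Z')\oplus\operatorname{Br}(C)$ is thus a quotient of the finitely generated group $\operatorname{Pic}(C')$.

Now apply (a) and the same sequence to $C$, which has dimension at most $1$. Finite fields and smooth projective curves over them have trivial Brauer group, so $T_p\operatorname{Br}(C)=0$. We may therefore assume that $Z$ is normal.

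*(c) Resolution.* Let $\pi:\widetilde Z\to Z$ be the resolution. By the Leray spectral sequence, the kernel of $\operatorname{Br}(Z)\to\operatorname{Br}(\widetilde Z)$ is a quotient of $H^0(Z,R^1\pi_*\mathbb G_m)$. We show that this group is finitely generated.

Choose an effective divisor $F$ whose support is the exceptional locus and such that $-F$ is $\pi$-ample. Choose $n_0\geq1$ with $H^1(F,\mathcal O_F(-nF))=0$ for all $n\ge n_0$. Work over the strict henselization of $Z$ at a point of $\pi(F)$, and take a line bundle on $\widetilde Z$ that is trivial on $n_0F$.

A trivializing section lifts successively to every $nF$. By the theorem on formal functions, its restriction to $F$ comes from a global section. This section vanishes nowhere, so the line bundle is trivial. Hence $H^0(Z,R^1\pi_*\mathbb G_m)$ embeds in the finitely generated group $\operatorname{Pic}_{n_0F/k}(k)$. ∎

## 3. An approximate Lefschetz theorem for line bundles

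In this section we work over $\mathbb F$. Let $Y$ be a smooth projective threefold and $D=\sum m_iD_i$ an effective divisor such that $H=\mathcal O_Y(D)$ is very ample. Let $t\in H^0(Y,H)$ be the equation of $D$, and write $\mathcal G(j)=\mathcal G\otimes H^j$. The schemes $nD$ are Gorenstein. In particular, they have no embedded points.

Let $\Lambda\subset\operatorname{Pic}(D)$ be a finitely generated subgroup that contains $H|_D$ and whose numerically trivial elements are torsion. Fix generators $L_1=H|_D,L_2,\dots,L_s$. For $B\in\operatorname{Pic}(D)$ put
$$\|B\|=\max_{i,j}\,|(B\cdot L_j\cdot D_i)|.$$
If $B\in\Lambda$ and $\|B\|=0$, then $B\cdot H=B^2=0$ on each $D_i$. By the Hodge index theorem on a resolution of $D_i$, the bundle $B$ is numerically trivial, hence torsion. So $\|\cdot\|$ defines a norm on $\Lambda\otimes\mathbb R$.

**Proposition 3.1.** *There is a constant $C_0$ with the following property. Let $A\ge C_0$, $h\ge1$ and $m\ge A^3h$ be integers. Let $L$ be a line bundle on $mD$ with $L|_D\in\Lambda$ and $\|L|_D\|\le h$. Then there is a line bundle $P$ on $Y$ with*
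$$\|P|_D-L|_D\|\le C_0\,h/A.$$

*Proof.* All implied constants depend only on $Y$, $D$ and the $L_j$. We take $A$ large in terms of these data.

**Step 0. Cohomology on $D$.** We claim that there is a positive integer $e=O(h)$ such that

* $L(e)|_D$ and $L^{-1}(e)|_D$ are globally generated;
* $H^1(D,L(j))=0$ for $|j|\ge2e$;
* $\sum_{j\in\mathbb Z}h^1(D,L(j))=O(h^3)$.

We can write $L|_D=\sum n_jL_j$ with $n_j=O(h)$, which gives the first property.

Fujita's vanishing theorem [Fu] holds on projective schemes in any characteristic. It gives $j_0$ such that $H^1(D,\mathcal G(j)\otimes B)=0$ for $\mathcal G\in\{\mathcal O_D,\omega_D\}$, all $j\ge j_0$ and all nef line bundles $B$. Taking $e\ge j_0$ and using Serre duality gives the second property.

A globally generated line bundle on $D$ has a section that is a nonzerodivisor. Therefore
$$h^0(D,L(j))\le h^0(D,\mathcal O_D(j+e)),\qquad h^2(D,L(j))\le h^0(D,\omega_D(e-j)). \tag{3}$$
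Also $\chi(D,L(j))$ is a polynomial of degree at most $2$ in $j,n_1,\dots,n_s$. Thus $h^1(D,L(j))=O(h^2)$ for $|j|\le2e$, and the third property follows.

**Step 1. Most sections extend.** For $Ah\le a\le2Ah$, put
$$Z_a=(m-2Ah+a)D,\qquad w_a=h^1(Z_a,L(a)).$$
Filtering by powers of $t$ and using Step 0 gives $w_a=O(h^3)$. For $a>Ah$ there is an exact sequence
$$0\to L(a-1)|_{Z_{a-1}}\xrightarrow{\ t\ }L(a)|_{Z_a}\to L(a)|_D\to0,$$
and $H^1(D,L(a))=0$. So the image of $H^0(Z_a,L(a))$ in $H^0(D,L(a))$ has codimension $w_{a-1}-w_a$.

These $Ah$ codimensions add up to $O(h^3)$. We can therefore fix $a$ with $Ah<a\le2Ah$ such that, with $Z=Z_a$, the image $V$ of $H^0(Z,L(a))$ in $H^0(D,L(a))$ satisfies
$$\operatorname{codim}V=O(h^2/A). \tag{4}$$

**Step 2. The fixed part is small.** Let $S_i$ be the normalization of $D_i$. We claim that $V$ pulls back to a nonzero linear system on $S_i$ whose fixed divisor $F_i$ satisfies
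$$H\cdot F_i=O(h/A^2). \tag{5}$$

Fix a finite morphism $\pi:D\to\mathbb P^2$ with $\pi^*\mathcal O(1)=H|_D$, and let $\pi_i:S_i\to\mathbb P^2$ be the induced map. Put $d=a-e\ge Ah/2$. For $\sigma\in H^0(D,L(e))$, let
$$U_\sigma=\{\phi\in H^0(\mathbb P^2,\mathcal O(d)):\ \sigma\,\pi^*\phi\in V\}.$$
By (4), $U_\sigma$ has codimension $O(h^2/A)$, so it is nonzero. Taking $\sigma$ nonzero on $S_i$ shows that $V$ is nonzero on $S_i$.

Now take $\sigma$ nonzero at the generic points of $S_i$ and of $F_i$. Every nonzero $\phi\in U_\sigma$ satisfies $\pi_i^*\operatorname{div}\phi\ge F_i$, and hence $\deg(\pi_i)\operatorname{div}\phi\ge\pi_{i*}F_i$. The greatest common divisor of the forms in $U_\sigma$ therefore has degree $\delta$ with $(H\cdot F_i)/\deg\pi_i\le\delta\le d$. It follows that
$$\operatorname{codim}U_\sigma\ge\binom{d+2}2-\binom{d-\delta+2}2\ge\frac{\delta d}2 .$$
This proves (5).

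Choose $s_0\in H^0(Z,L(a))$ nonzero on every $S_i$. Then choose $s_1\in H^0(Z,L(a))$ outside finitely many proper subspaces, so that it is nonzero on every $S_i$ and
$$\min\bigl(\operatorname{div}(s_0|_{S_i}),\operatorname{div}(s_1|_{S_i})\bigr)=F_i\quad\text{for all }i.$$

**Step 3. Approximating $s_1/s_0$ by a rational function.** Put $b=10a$ and consider the linear map
$$H^0(Y,H^b)^{\oplus2}\to H^0(Z,L(a+b)),\qquad(f_0,f_1)\mapsto f_0s_1-f_1s_0.$$
The source has dimension $2000\,(H^3)a^3/6+O(a^2)$. By (3) and $e\le a$, the target has dimension at most
$$\sum_{j\le12a}h^0(D,\mathcal O_D(j))=1728\,(H^3)a^3/6+O(a^2).$$
Since $a>A$ is large, there is a nonzero pair $(f_0,f_1)$ in the kernel.

Let $\Gamma$ be the largest effective divisor on which both $f_0$ and $f_1$ vanish. Dividing by its equation gives sections $g_0,g_1$ of $P'=H^b\otimes\mathcal O(-\Gamma)$ with no common divisorial zero. The multiplicities of $\Gamma$ are at most $\Gamma\cdot H^2\le b(H^3)$. Put
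$$n=m-2Ah+a-b(H^3),$$
so that $n\ge m/2$. Then
$$g_0s_1=g_1s_0\quad\text{on }nD. \tag{6}$$
Indeed, this holds at the generic points of $nD$, and $nD$ has no embedded points.

At the generic point of $D_i$, both $s_0$ and $s_1$ are units, and so is at least one of $g_0,g_1$. By (6), both $g_0$ and $g_1$ are units there. All four sections are thus nonzerodivisors on $nD$. Put
$$G_i=\min\bigl(\operatorname{div}(g_0|_{S_i}),\operatorname{div}(g_1|_{S_i})\bigr),\qquad P=P'(-a).$$
On $S_i$, equation (6) gives $\operatorname{div}g_0-\operatorname{div}s_0=\operatorname{div}g_1-\operatorname{div}s_1=G_i-F_i$. Hence
$$(P\otimes L^{-1})|_{S_i}\cong\mathcal O_{S_i}(G_i-F_i). \tag{7}$$

**Step 4. Bounding $G_i$ by Bézout's theorem.** Let $\gamma\subset D$ be an integral curve. Let $R$ be the local ring of $Y$ at its generic point, and put $\bar R=R/(t^n)$. Trivialize all line bundles there. By (6), the ideals $s_0\cdot(g_0,g_1)$ and $g_0\cdot(s_0,s_1)$ of $\bar R$ are equal.

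For a nonzerodivisor $s$ and an ideal $I$ of finite colength, we have $\operatorname{len}\bar R/sI=\operatorname{len}\bar R/(s)+\operatorname{len}\bar R/I$. Therefore
$$\operatorname{len}R/(g_0,g_1)\ \ge\ \operatorname{len}\bar R/(g_0,g_1)\ \ge\ \operatorname{len}\bar R/(g_0)-\operatorname{len}\bar R/(s_0).$$

Multiply by $H\cdot\gamma$ and sum over $\gamma$. The left side contributes at most the degree of the effective cycle $\operatorname{div}g_0\cdot\operatorname{div}g_1$. By the Hodge index theorem, this degree is
$$P'^2\cdot H\le(P'\cdot H^2)^2/(H^3)\le b^2(H^3).$$
By (7), the right side contributes
$$(P-L)\cdot H\cdot[nD]=n\sum_im_i\,H\cdot(G_i-F_i).$$
Using (5) and $n\geq m/2\ge A^3h/2$, we obtain
$$\sum_im_i\,H\cdot G_i\le\sum_im_i\,H\cdot F_i+2b^2(H^3)/m=O(h/A).$$

Finally, there is a constant $c$ such that all the classes $cH\pm L_j$ are nef on $D$. So (7) gives
$$|(P-L)\cdot L_j\cdot D_i|\le c\,H\cdot(G_i+F_i)=O(h/A).\qquad∎$$

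## 4. Proof of Theorem C

Replacing $D$ by a multiple, we may assume that $H=\mathcal O(D)$ is very ample. Let $\nu_i:\widetilde D_i\to Y$ be the desingularized components of $D=\sum m_iD_i$.

Choose a finite field $k$ over which these data, and generators of the Néron–Severi group of $Y$, are defined. In this section the same letters denote the models over $k$. We apply §3 with $\Lambda=\operatorname{Pic}(D)$. By the choice of $k$, the bundle $P$ of Proposition 3.1 may be taken in $\operatorname{Pic}(Y)$.

Let $c\in\mathsf H(Y)$. By hypothesis and (T2), $T_p\operatorname{Br}(\widetilde D_i)=0$ for all $i$. Lemma 2.1 gives $T_p\operatorname{Br}(mD)=0$ for every $m\ge1$. By (2),
$$c|_{mD}\in\operatorname{Pic}(mD)\otimes\mathbb Z_p\qquad\text{for all }m\geq1. \tag{8}$$

Let $\bar\Lambda$ be the cokernel of $\operatorname{Pic}(Y)\to\Lambda$ modulo torsion. Give $\bar\Lambda\otimes\mathbb R$ the quotient norm. Let $\lambda\in\bar\Lambda\otimes\mathbb Z_p$ be the image of $c|_D$.

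**Claim.** $\lambda=0$.

Suppose not. Then $\bar\Lambda$ has rank $\rho\ge1$, and $\lambda$ is $p^v$ times a primitive vector for some $v\geq0$. For $m=p^n$, let $\bar\Lambda_m$ be the image of $\operatorname{Pic}(mD)$ in $\bar\Lambda$.

The $n$-th power of the absolute Frobenius of $mD$ factors through $D$. So the $m$-th power of every line bundle on $D$ extends to $mD$, and $m\bar\Lambda\subset\bar\Lambda_m$. By (8), we also have $\lambda\in\bar\Lambda_m\otimes\mathbb Z_p$. Hence
$$[\bar\Lambda:\bar\Lambda_m]\le p^vm^{\rho-1}.$$
By Minkowski's theorem, there is a nonzero $x\in\bar\Lambda_m$ with $\|x\|=O(m^{1-1/\rho})$.

Lift $x$ to $L\in\operatorname{Pic}(mD)$. The image of $\operatorname{Pic}(Y)$ is a lattice in the kernel of $\Lambda\otimes\mathbb R\to\bar\Lambda\otimes\mathbb R$. After twisting $L$ by a line bundle on $Y$, we may thus assume that $\|L|_D\|\le\|x\|+O(1)$. The norms of nonzero elements of $\bar\Lambda$ are bounded below. So the positive integer $h=\|L|_D\|$ satisfies $h\le C_1\|x\|$, with $C_1$ independent of $m$.

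Fix an integer $A>\max(C_0,C_0C_1)$. Since $h=O(m^{1-1/\rho})$, we have $m\ge A^3h$ for large $m$. Proposition 3.1 then gives $P\in\operatorname{Pic}(Y)$ with
$$\|x\|\le\|L|_D-P|_D\|\le C_0h/A\le C_0C_1\|x\|/A<\|x\|.$$
This contradiction proves the claim.

By the claim, there is $c_0\in\operatorname{Pic}(Y)\otimes\mathbb Q_p$ such that $c'=c-c_0$ restricts to zero in $\mathsf H(D)_{\mathbb Q}$. Regard $c'$ as a crystalline class by (T1). Then $\nu_i^*c'=0$ for all $i$, so
$$c'\cup c_1(H)=\sum_im_i\,\nu_{i*}\nu_i^*c'=0.$$
The hard Lefschetz theorem in crystalline cohomology [De2, KM] gives $c'=0$.

Thus $\operatorname{Pic}(Y)\otimes\mathbb Q_p\to\mathsf H(Y)_{\mathbb Q}$ is surjective. The same holds over every finite extension of $k$. By (T2), $T^1(Y_{\mathbb F})$ is spanned by divisor classes for every $\ell\neq p$. The $\ell$-adic hard Lefschetz theorem gives $T^2(Y_{\mathbb F})=c_1(H)\cup T^1(Y_{\mathbb F})$, so $T^2$ is also spanned by algebraic classes. Codimensions $0$ and $3$ are trivial. ∎

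## 5. Siegel modular threefolds

Fix $M\ge3$. Let $\mathcal A$ be the moduli scheme over $\mathbb Z[1/M,\zeta_M]$ of principally polarized abelian surfaces with symplectic level $M$ structure. Let $Y$ be its toroidal compactification for the Igusa cone decomposition. Let $\Delta$ be the reduced boundary and $\omega$ the determinant of the Hodge bundle.

We have $\mathcal A(\mathbb C)=\Gamma_2(M)\backslash\mathbb H_2$, where $\Gamma_2(M)\subset\mathrm{Sp}_4(\mathbb Z)$ is the principal congruence subgroup. We write points of the Siegel half-space $\mathbb H_2$ as $\Omega=\begin{pmatrix}\tau&z\\z&\tau'\end{pmatrix}$, and put $\mathbf e(x)=e^{2\pi ix}$. We recall three standard facts.

**(S1)** The scheme $Y$ is smooth and projective, with geometrically connected fibres. The class $n\omega-\Delta$ is ample on the fibres for all sufficiently large $n\in\mathbb Q$.

Indeed, $\omega$ descends to an ample class on the minimal compactification, of which $Y$ is a normalized blow-up along the boundary [FC, IV.6.7, V.2.5, V.5.8]. The exceptional divisor is a multiple of $\Delta$, because all rays of the cone decomposition are $\mathrm{GL}_2(\mathbb Z)$-conjugate.

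**(S2)** The group $\mathrm{Sp}_4(\mathbb Z)$ permutes the components of $\Delta$ transitively. The open stratum of each component is isomorphic, over $\mathbb Z[1/M,\zeta_M]$, to the universal elliptic curve $\mathcal E_M$ over the open modular curve of level $M$. It parametrizes semi-abelian surfaces of toric rank one.

Near the standard stratum $\iota:\mathcal E_M\to Y$, complex coordinates are $\tau$, $z$ and $w=\mathbf e(\tau'/M)$. The stratum is $w=0$, with fibre coordinate $u=z/M\in\mathbb C/(\mathbb Z+\mathbb Z\tau)$ [Ig1; FC, IV.6].

**(S3)** Igusa's cusp form $\chi_{10}$ of weight $10$ and level one vanishes on $\mathbb H_2$ exactly at the polarized products of elliptic curves. Suitably normalized, it has integral Fourier coefficients, and the coefficient of $\mathbf e(\tau+z+\tau')$ is $1$ [Ig2].

By the $q$-expansion principle, $\chi_{10}$ defines a section of $\omega^{10}$ that is nonzero on every fibre of $Y$. On every fibre it vanishes to order exactly $M$ along each component of $\Delta$. Its divisor on $\mathcal A$ is flat over the base. So each of its zeros on $\mathcal A_{\mathbb F}$ is a specialization of a polarized product of elliptic curves, and is therefore such a product.

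**Proposition 5.1.** *If $p\nmid M$, then $Y_{\mathbb F}$ has an effective ample divisor each of whose components is rationally dominated by a product of two curves.*

*Proof.* We work over $\mathbb F$ and apply a multiplicative Hecke operator to $\chi_{10}$, as Gritsenko and Nikulin do over $\mathbb C$ [GN].

Let $r\nmid pM$ be a prime. Let $\mathcal A'\to\mathcal A$ be the finite étale cover that classifies maximal isotropic subgroups $C\subset A[r]$ of the universal abelian surface $A$. Its degree is $d=(r+1)(r^2+1)$. The quotient $A/C$ is principally polarized, and the étale isogeny $A\to A/C$ identifies the Hodge bundles. So $\chi_{10}(A/C)$ is a section of $\omega^{10}$ on $\mathcal A'$. Let $\Phi\in H^0(\mathcal A,\omega^{10d})$ be its norm.

*The order of $\Phi$ along the boundary.* Complete the function field of $Y$ at a component of $\Delta$, and extend the normalized valuation $v$ to finite extensions. For a principally polarized abelian surface $B$ over such a field with reduction of toric rank one, let $\delta(B)>0$ be the valuation of its period. This is the value of the monodromy pairing on a generator. We have $\delta(A)=M$.

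By (S3), $v(\chi_{10}(B))=\delta(B)$ whenever $B$ specializes to a generic point of the boundary. This applies to each $A/C$, because its semi-abelian reduction is isogenous to that of $A$ by an étale isogeny.

Let $\mu_r\subset A[r]$ be the $r$-torsion of the torus, and put $\epsilon=|C\cap\mu_r|\in\{1,r\}$. The isogeny $A\to A/C$ induces a map of index $\epsilon$ on character groups. Since it multiplies the polarization by $r$, it induces a map of index $r/\epsilon$ on period lattices. Functoriality of the monodromy pairing gives
$$(r/\epsilon)\,\delta(A/C)=\epsilon\,\delta(A).$$
Exactly $r+1$ of the subgroups $C$ contain $\mu_r$, and $r^2(r+1)$ do not. Hence
$$v(\Phi)=(r+1)\,rM+r^2(r+1)\,M/r=2r(r+1)M.$$

*The divisor.* Let $D$ be the closure in $Y$ of the divisor of $\Phi$ on $\mathcal A$. We have shown that
$$D\sim10(r+1)(r^2+1)\,\omega-2r(r+1)M\,\Delta.$$
The ratio of the two coefficients tends to infinity with $r$. By (S1), $D$ is ample for large $r$.

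A point of $D\cap\mathcal A$ corresponds to a surface $A$ for which some $A/C$ is a polarized product $E_1\times E_2$. By the dual isogeny, $A\cong(E_1\times E_2)/C'$ for a maximal isotropic subgroup $C'$ of the $r$-torsion.

Let $U$ be the open modular curve of level $Mr$. Over $U\times U$, the $Mr$-torsion of $E_1\times E_2$ is constant. So each of the finitely many choices of $C'$ and of a level $M$ structure on the quotient defines a morphism $U\times U\to\mathcal A$. The union of the images is $D\cap\mathcal A$. Every component of $D$ is therefore dominated by $U\times U$. ∎

*Proof of Theorem B.* Combine Proposition 5.1, (T3) and Theorem C. ∎

## 6. CM forms as boundary values

**Proposition 6.1.** *Let $M=N^{12}$, and let $g(\tau)=f(d\tau/N)$ be a basis element (1) for which $f$ has CM. There is a holomorphic $2$-form $\Theta$ on $Y_{\mathbb C}$ with $\iota^*\Theta=g(\tau)\,d\tau\wedge du$.*

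*Proof.* **Reduction to binary theta series.** Let $K\subset\mathbb C$ be the CM field of $f$, with discriminant $d_K$. By [Ri],
$$f=\sum_{\mathfrak a}\psi(\mathfrak a)\,\mathbf e(\operatorname{Nm}(\mathfrak a)\tau),$$
where $\psi$ is a Hecke character of conductor $\mathfrak m$ and $N_f=|d_K|\operatorname{Nm}\mathfrak m$. On principal ideals, $\psi((x))=\eta(x)x^2$ for a character $\eta$ modulo $\mathfrak m$. Note that $N^2\in\mathfrak m$ and $d_K\mid N^2$.

Split the sum into ideal classes, writing $\mathfrak a=x\mathfrak b^{-1}$ with $\mathfrak b$ integral and prime to $\mathfrak m$. This expresses $g$ as a linear combination of series
$$\theta(\tau)=\sum_{x\in x_0+L}x^2\,\mathbf e(Q(x)\tau),\qquad L=N^2\mathfrak b,\quad x_0\in\mathfrak b,\quad Q(x)=\frac{d\,x\bar x}{N\operatorname{Nm}\mathfrak b}.$$
It suffices to treat one such series.

Put $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$, and let $L^\vee$ be the dual lattice for this pairing. Then $Q(L)\subset\mathbb Z$ and $x_0\in L^\vee$. The order $|L^\vee/L|=(dN^3)^2|d_K|$ divides $M$. Since $L$ has rank two, inverting its Gram matrix shows that $MQ(L^\vee)\subset\mathbb Z$.

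**Theta series of degree two.** For $\mu\in(L^\vee/L)^2$ and $\xi\in\mathbb C^2$, put
$$\vartheta_\mu(\Omega,\xi)=\sum_{v\in\mu+L^2}\mathbf e_v(\Omega)\,\mathbf e({}^t\xi v),\qquad\mathbf e_v(\Omega)=\mathbf e\bigl(Q(x)\tau+\langle x,y\rangle z+Q(y)\tau'\bigr).$$
Here $v={}^t(x,y)\in K^2\subset\mathbb C^2$.

Let $\gamma\in\mathrm{Sp}_4(\mathbb Z)$, and let $J=J(\gamma,\Omega)$ be the usual $2\times2$ automorphy factor. The theta transformation formula [AZ, Chapter 1] reads
$$\vartheta_\mu(\gamma\Omega,{}^tJ^{-1}\xi)=\det J\,\sum_{\mu'}\varrho(\gamma)_{\mu\mu'}\,\vartheta_{\mu'}(\Omega,\xi). \tag{9}$$
Here $\varrho$ is the finite Weil representation. It is trivial on $\Gamma_2(M)$, because $L$ has even rank and level dividing $M$. The usual exponential factor, quadratic in $\xi$, is absent because the linear form $x\mapsto x$ on $L\otimes\mathbb R=\mathbb C$ is isotropic for $Q$.

Put $T_\mu(\Omega)=\sum_v v\,{}^tv\;\mathbf e_v(\Omega)$. The terms of degree two in $\xi$ in (9) give
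$$T_\mu(\gamma\Omega)=\det J\,\sum_{\mu'}\varrho(\gamma)_{\mu\mu'}\,J\,T_{\mu'}(\Omega)\,{}^tJ. \tag{10}$$

Let $\beta(v)$ be the wedge product of the two entries of the column $d\Omega\cdot v$:
$$\beta(v)=x^2\,d\tau\wedge dz+xy\,d\tau\wedge d\tau'+y^2\,dz\wedge d\tau'.$$
It is linear in $v\,{}^tv$. Since $\gamma^*d\Omega={}^tJ^{-1}d\Omega\,J^{-1}$, the pullback by $\gamma$ of $\beta(Jv)$ is $(\det J)^{-1}\beta(v)$. So by (10), the holomorphic $2$-forms
$$\Theta_\mu=\sum_{v\in\mu+L^2}\mathbf e_v(\Omega)\,\beta(v)$$
satisfy $\gamma^*\Theta_\mu=\sum_{\mu'}\varrho(\gamma)_{\mu\mu'}\Theta_{\mu'}$. They descend to $\mathcal A_{\mathbb C}$, and their span is stable under $\mathrm{Sp}_4(\mathbb Z)$.

**Behaviour at the boundary.** In the coordinates of (S2), $d\tau'$ is a constant multiple of $dw/w$. A term with $y=0$ does not involve $d\tau'$. A term with $y\ne0$ contains the factor $w^{MQ(y)}$, and $MQ(y)\ge1$. So each $\Theta_\mu$ is regular along the standard stratum.

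By transitivity, each $\Theta_\mu$ is regular along all open boundary strata. By Hartogs' theorem it is regular on $Y_{\mathbb C}$. On pulling back to $w=0$, only the terms with $y=0$ survive. Therefore
$$\iota^*\Theta_{(x_0,0)}=\theta(\tau)\,d\tau\wedge dz=M\,\theta(\tau)\,d\tau\wedge du.\qquad∎$$

## 7. Proof of Theorem A

Put $E=E(N)$ and $M=N^{12}$, so that $p\nmid M$. Consider the maps
$$Y\xleftarrow{\ \iota\ }\mathcal E_M\xrightarrow{\ \kappa\ }\mathcal E_N\xrightarrow{\ j\ }E$$
over $\mathbb Z[1/N,\zeta_M]$. Here $\kappa$ is the natural finite étale map and $j$ is the open immersion.

Each of these schemes is either smooth and proper, or the complement of a relative normal crossings divisor in a smooth proper scheme. A place of $\overline{\mathbb Q}\subset\mathbb C$ above $p$ therefore identifies their $\ell$-adic cohomology over $\mathbb C$ and over $\mathbb F$, compatibly with the three maps.

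### The cohomology of $E$

Let $W\subset H^2(E_{\mathbb C},\mathbb Q)$ be spanned by the zero section and the components of the fibres, and let $V=W^\perp$. Then $H^2=W\oplus V$, and $V$ is the parabolic cohomology of weight $3$. By [Sh1],
$$V_{\mathbb C}=S_3(\Gamma(N))\oplus\overline{S_3(\Gamma(N))},$$
where a cusp form $g$ corresponds to $g(\tau)\,d\tau\wedge du$.

The Hecke operators of $\Gamma_0(N^2)\cap\Gamma_1(N)$ of index prime to $N$ act semisimply on $V$. The set of $f\in\mathcal F_N$ with CM by a given field $K$ is stable under Galois conjugation. So there is a rational decomposition
$$V=V^{\rm nc}\oplus\bigoplus_KV^K,\qquad\dim V^K=2s_K(N).$$
Here $V^K_{\mathbb C}$ is spanned by the basis elements (1) with CM by $K$ and their complex conjugates. We call $\bigoplus_KV^K$ the *CM part*.

By Deligne [De1], for sufficiently divisible $n$ the $p^n$-Frobenius preserves each summand tensored with $\mathbb Q_\ell$. Its eigenvalues on a summand are the $n$-th powers of the roots $\alpha$ of
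$$X^2-a_p(f)X+\varepsilon_f(p)p^2,$$
where $f$ runs through the corresponding newforms. Every field $K$ that occurs is unramified at $p$, since $d_K\mid N^2$. There are three cases.

* Suppose $f$ has CM by $K$ and $p$ is inert. Then $a_p(f)=0$, so $\alpha/p$ is a root of unity.
* Suppose $f$ has CM by $K$ and $p$ splits. Then $\alpha=\psi(\mathfrak p)$ for a prime $\mathfrak p\mid p$. A power of $\alpha/p$ generates a nontrivial power of $\mathfrak p/\bar{\mathfrak p}$, so $\alpha/p$ is not a root of unity.
* Suppose $f$ has no CM. If $\alpha/p$ is a root of unity for one root, then it is for both. In that case $a_p(f)/p$ is an algebraic integer, so $p\in\Sigma_N$.

Consequently
$$T^1(E_{\mathbb F})\supset\Bigl(W\oplus\bigoplus_{p\text{ inert in }K}V^K\Bigr)\otimes\mathbb Q_\ell(1), \tag{11}$$
with equality if $p\notin\Sigma_N$. The fields in which $p$ splits contribute no Tate classes.

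### Proof of (1)

Let $p$ be inert in $K$. The image of $\iota^*$ on $H^2(Y_{\mathbb C},\mathbb C)$ is defined over $\mathbb Q$, and so is stable under complex conjugation. Proposition 6.1 therefore gives
$$\kappa^*j^*V^K\subset\iota^*H^2(Y_{\mathbb C},\mathbb Q).$$

Now pass to characteristic $p$, and let $x\in V^K\otimes\mathbb Q_\ell(1)$. Then $\kappa^*j^*x=\iota^*y$ for some $y\in H^2(Y_{\mathbb F},\mathbb Q_\ell(1))$. All the maps commute with Frobenius, and $x\in T^1(E_{\mathbb F})$. Projecting to generalized eigenspaces, we may thus take $y\in T^1(Y_{\mathbb F})$.

By Theorem B, $y$ is a $\mathbb Q_\ell$-combination of divisor classes. Hence so is
$$j^*x=(\deg\kappa)^{-1}\kappa_*\iota^*y.$$
Divisors on $\mathcal E_N$ extend to $E$, and the kernel of $j^*$ is spanned by components of the singular fibres. So $x$ is algebraic.

The right side of (11) is therefore spanned by divisor classes, and the Picard number of $E_{\mathbb F}$ is at least $\dim W+r(N,p)$. The singular fibres are $N$-gons in every characteristic prime to $N$. By the Shioda–Tate formula [Sh1], the Mordell–Weil rank is the Picard number minus $\dim W$. It is thus at least $r(N,p)$.

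### Proof of (2)

If $p\notin\Sigma_N$, then (11) is an equality. So $E_{\mathbb F}$ satisfies the Tate conjecture, and the rank equals $r(N,p)$.

For an elliptic surface over a finite field, the Tate conjecture implies that the Brauer group and the Tate–Shafarevich group of the generic fibre are finite. It also implies the full Birch–Swinnerton-Dyer conjecture for the generic fibre [Mi1, KT]. This gives the remaining assertions.

### Proof of (3)

This is a standard application of Serre's method [Se], which is also used in [Lo]. The set $\mathcal F_N$ is finite, so we may fix one $f\in\mathcal F_N$ without CM.

Suppose that $a_p(f)/p$ is an algebraic integer. It lies in the coefficient field of $f$, and by Deligne's bound all its conjugates have absolute value at most $2$. It therefore lies in a finite set independent of $p$. Let $G$ be the image of an $\ell$-adic Galois representation attached to $f$. At such primes $p\neq\ell$, the function $\operatorname{tr}^2/\det$ on $G$ takes only finitely many values on the Frobenius elements.

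Since $f$ has no CM, the Zariski closure of every open subgroup of $G$ contains $\mathrm{SL}_2$ [Ri]. So $\operatorname{tr}^2/\det$ is not constant on any nonempty open subset of the compact $\ell$-adic Lie group $G$. Its level sets are closed analytic subsets with empty interior, and thus have Haar measure zero. By the Chebotarev density theorem, the primes in question have density zero. ∎

### The example

Let $N>3$ be a prime with $N\equiv3\pmod4$. The only possible CM field is $K=\mathbb Q(\sqrt{-N})$, and $\psi$ has conductor $(1)$ or $(\sqrt{-N})$. Put $h=h(-N)$.

There are $h$ characters of conductor $(1)$. Each gives a newform of level $N$, and so two basis elements (1).

For conductor $(\sqrt{-N})$, the character $\eta$ is one of the $(N-3)/2$ nontrivial even characters of $\mathbb F_N^\times$. Each gives $h$ newforms of level $N^2$, and each of these gives one basis element.

Thus $s_K(N)=2h+h(N-3)/2=h(N+1)/2$. The prime $p$ is inert in $K$ exactly when it is a non-residue modulo $N$, and then $r(N,p)=(N+1)h$.
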